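\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}{Proposition}[section]

\def\mn{\medskip\noindent}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\var}{\operatorname{var}}

\begin{document}

\title{Amenability and the Two Phase Transitions\\ of the Contact Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Durrett and Jung showed that the contact process on their ``big
world'' graph has two phase transitions when the range of the local
connections is large. We remove the restriction on the range, and we
identify all transitive graphs with this behavior: the critical values
for weak and strong survival are different if and only if the graph is
nonamenable. This answers a question of Lyons. The result holds in
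discrete and in continuous time, and does not require unimodularity.
\end{abstract}

\section{Introduction}

The small world of Watts and Strogatz (1998) is a lattice with some
random long edges. Durrett and Jung (2007) studied a variant in which
the sites of a large $d$-dimensional torus are joined when their
$\ell^\infty$ distance is at most $m$, and are also paired by a uniform
random matching. Seen from a fixed site, this graph converges to what
they call the big world $\mathcal B_m$. It is the Cayley graph of the
free product $\mathbf Z^d*(\mathbf Z/2\mathbf Z)$ whose generators are
the $y\in\mathbf Z^d$ with $0<\|y\|_\infty\le m$, which give the
short-range edges, and the generator of the second factor, which gives
the long-range edges.

Their contact process runs in discrete time. An infected site passes
the infection to itself and to each short-range neighbor with
probability $\alpha/(2m+1)^d$, and to its long-range neighbor with
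probability $\beta$. They fix $r=\alpha/\beta$ and vary
$\lambda=\alpha+\beta$. Their main theorem says that there are two
phase transitions when $m\ge m_0(r)$. The range has to be large because
the proof is a comparison with branching random walk.

We will work in the following setting. The graph $G$ is infinite,
connected and locally finite, $V$ is its vertex set, $0$ is a fixed
vertex, and $\Gamma$ is a group of automorphisms acting transitively on
$V$. We are given $\Gamma$-invariant weights $w(x,y)=w(y,x)\ge0$ with
$\sum_yw(x,y)=1$. For $x\ne y$ we assume that $w(x,y)>0$ exactly when
$x$ and $y$ are neighbors. In {\it discrete time}, each $x$ infected at
time $t$ infects each $y$ independently with probability
$\min\{1,\lambda w(x,y)\}$, and the sites so infected form the state at
time $t+1$. In {\it continuous time}, an infected $x$ infects $y$ at
rate $\lambda w(x,y)$ and recovers at rate 1. All of our results apply
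to both models. The graph is {\it amenable} if
$\inf|\partial F|/|F|=0$, where $F$ runs over the finite nonempty
subsets of $V$ and $\partial F$ is the set of edges leaving $F$.

Write $\xi^x_t$ for the infected set at time $t$ when only $x$ is
infected at time 0. The critical values for weak and strong survival
are
\begin{align*}
\lambda_1&=\inf\{\lambda:\PP(\xi^0_t\ne\emptyset\text{ for all }t)>0\},\\
\lambda_2&=\inf\{\lambda:\PP(0\in\xi^0_t\text{ for arbitrarily large }t)>0\}.
\end{align*}
It is standard that $1\le\lambda_1\le\lambda_2<\infty$. In discrete time
$\lambda_2\le1/\max w$, since at that value the infection can pass back
and forth forever. Durrett and Jung define the second critical value by
the condition $\liminf_t\PP(0\in\xi^0_t)>0$. Their value is at least as
large as ours, so $\lambda_1<\lambda_2$ here implies the same inequality
in their sense.

On $\mathbf Z^d$ the two values coincide by the work of Bezuidenhout
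and Grimmett (1990). On homogeneous trees of degree at least three they
differ, as shown by Pemantle (1992), Liggett (1996) and Stacey (1996).
Schonmann (2001) separated them on transitive graphs whose edge
isoperimetric constant is at least $1/\sqrt2$ times the degree. For
general nonamenable groups, Swart (2009) proved that the process dies
out at $\lambda_1$. In Section 8 of his survey, Lyons (2000) asked
whether the critical values agree on all amenable transitive graphs and
differ on all nonamenable ones. We answer both parts of the question.

\begin{theorem}\label{main}
$\lambda_1<\lambda_2$ if and only if $G$ is nonamenable. In particular,
$\lambda_1<\lambda_2$ on $\mathcal B_m$ for all $d\ge1$, $m\ge1$ and
$0<r<\infty$.
\end{theorem}

The statement about $\mathcal B_m$ is a special case because
$\mathbf Z^d*(\mathbf Z/2\mathbf Z)$ contains a free group of rank two.
The theorem is the combination of an upper bound and a lower bound on
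$\lambda_2$. Let $T_t(x,y)=\PP(y\in\xi^x_t)$, and let $\|\cdot\|$ be the
operator norm on $\ell^2(V)$.

\begin{prop}\label{upper}
If $G$ is amenable then $\lambda_2\le\lambda_1$.
\end{prop}

\begin{prop}\label{lower}
If $G$ is nonamenable then there are $\lambda>\lambda_1$ and $C,c>0$ for
which $\|T_t\|\le Ce^{-ct}$ for all $t$. Consequently
$\lambda_2>\lambda_1$.
\end{prop}

Proposition \ref{upper} is proved in Section \ref{secub}. We show that
below $\lambda_2$, infections started far apart are unlikely ever to
meet. If the process also survives, it therefore multiplies like a
branching process. On an amenable graph this multiplication can be
arranged to take place inside a finite set, which is impossible. The
first step uses the next result, which holds on every transitive graph.
Sums over time always run over the integers.

\begin{theorem}\label{green}
If $\lambda<\lambda_2$ then $\sup_{x,y}\sum_{s\ge t}T_s(x,y)\to0$ as
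$t\to\infty$. Hence
$\lambda_2=\sup\{\lambda:\sum_t\PP(0\in\xi^0_t)<\infty\}$.
\end{theorem}

\noindent This is a counterpart for $\lambda_2$ of the sharpness of the
first transition, for which see Aizenman and Barsky (1987) and Aizenman
and Jung (2007). Our argument was suggested by the proof of
Duminil-Copin and Tassion (2016). On homogeneous trees Lalley (1999)
showed that $\PP(0\in\xi^0_t)$ decays exponentially below $\lambda_2$.

Proposition \ref{lower} is proved in Sections \ref{secsc} and
\ref{seclb}. Forcing the infection to follow a random walk scatters it
over the graph, but has exponentially small probability. If a scattering
move has probability $u$, we let every descendant of a critical infection
try it. This raises the probability to about $u^{1/2}$ and scatters
nearly as well. By iterating we obtain moves whose cost is negligible in
comparison with the scattering they produce.

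The analogue of Proposition \ref{lower} for unoriented percolation gives
the inequality $p_c<p_u$ conjectured by Benjamini and Schramm (1996).
Hutchcroft (2019, 2020) introduced the approach through the $\ell^2$ norm
and treated hyperbolic and nonunimodular graphs. A proof for all
nonamenable quasi-transitive graphs is given in a recent preprint of
OpenAI (2026). We use none of these results, but we take two ideas from
that preprint. One is to study rules that select an endpoint in a
critical cluster, and to drive the ratio of their logarithmic cost to
their logarithmic spread to zero. The other is to discard connections
that use a scattering move, which removes much of the mass of the
connection kernel and little of its norm. The constructions there rely on
exchanging pieces of unoriented clusters on unimodular graphs. Ours rely
on the Markov property in time.

The same method bounds the mean size of the critical process.

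\begin{theorem}\label{mean}
If $G$ is nonamenable and $\lambda=\lambda_1$, there is a $C$ so that
$1\le\EE|\xi^0_t|\le C$ for $t=0,1,2,\ldots$.
\end{theorem}

\noindent This is due to Morrow, Schinazi, and Zhang (1994) for trees,
and to Durrett and Jung for the big world.

We should point out two things that are not proved here. We give no
explicit lower bound on the gap $\lambda_2-\lambda_1$. On amenable graphs
we do not show that $\liminf_t\PP(0\in\xi^0_t)>0$ for every
$\lambda>\lambda_1$, so the amenable half of Theorem \ref{main} concerns
strong survival in the usual sense defined above.

\section{Couplings, Moments and Growth Rates}\label{secpre}

We build the processes from all initial states on one graphical
representation; see Liggett (1999). In discrete time it consists of
independent arrows from $(x,s)$ to $(y,s+1)$. In continuous time it
consists of Poisson processes of arrows and recovery marks. The
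{\it instructions} at $x$ are the arrows leaving $x$ and the recovery
marks at $x$. The process is additive:
$\xi^A_t=\bigcup_{x\in A}\xi^x_t$. Since $w$ is symmetric, reversing time
and the arrows preserves the law. Thus $T_t$ is symmetric, and if
$\tilde\xi$ is an independent copy of $\xi$ then
\begin{equation}\label{dual}
\PP(\xi^x_t\cap\tilde\xi^y_t\ne\emptyset)=T_{2t}(x,y).
\end{equation}

From now on $s,t,\ell$ are integer times, while $v$ may be a real time in
the continuous model. Constants $C$ can change from line to line and may
depend on $G$, $w$ and $\lambda$. Put
$$
\mu_t=\EE|\xi^0_t|,\qquad\chi_t=\sum_{s=0}^t\mu_s .
$$

A {\it kernel} is a nonnegative function on $V\times V$. If a kernel $K$
is $\Gamma$-invariant, its row sums have a common value $|K|$, which we
call its {\it mass}. The norm of a kernel is increasing in its entries,
and by Schur's test $\|K\|^2$ is at most the largest row sum times the
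largest column sum. With additivity and the Markov property this gives
$$
T_{s+t}\le T_sT_t,\qquad\mu_{s+t}\le\mu_s\mu_t,\qquad\|T_t\|\le\mu_t .
$$
In continuous time these inequalities also hold for real times, and
$\mu_v\le e^\lambda$ for $v\le1$.

Two more definitions let us treat the models together. In discrete time
let $\bar\xi^x_s=\xi^x_s$ and $W^x_t=\sum_{s=0}^t|\xi^x_s|$. In
continuous time let $\bar\xi^x_s$ be the set of sites infected at some
moment of $[s-1,s]$, and let $W^x_t$ be $\sum_{s=0}^t|\xi^x_s|$ plus the
number of arrows that leave infected sites during $[0,t]$. In both cases
\begin{equation}\label{bar}
\sum_{s=1}^t|\bar\xi^x_s|\le W^x_t,\qquad
\PP(y\in\bar\xi^x_s)\le e\,T_s(x,y).
\end{equation}
In continuous time the second inequality holds because an infected site
has probability $1/e$ of seeing no recovery mark for one unit of time.

Two processes {\it meet} if they occupy a common site at the same time.

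\begin{lemma}\label{couple}
Let $x_1,\ldots,x_N$ be distinct. The graphical representation can be
coupled with independent contact processes $\zeta^1,\ldots,\zeta^N$
started from these sites so that $\xi^{x_i}$ and $\zeta^i$ agree, and use
the same instructions, up to and including the first time two of the
$\zeta^i$ meet. For $i=1$ they agree forever. Consequently, for any
function $\phi\ge0$ of $(\xi^x_t,W^x_t)$,
\begin{equation}\label{meet}
\sum_{x'\ne x}\EE(\phi\,;\ \xi^x\text{ and }\xi^{x'}\text{ meet by time }t)
\le e\chi_t\,\EE(\phi\,W^x_t).
\end{equation}
\end{lemma}

\begin{proof}
Run the $\zeta^i$ on independent graphical representations. Form a new
representation by taking, at each site and time, the instructions of the
lowest numbered $\zeta^i$ currently occupying the site, and fresh
instructions if there is none. The choice depends only on the past, so
the new representation has the correct law, and the stated agreement is
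immediate. For (\ref{meet}) take $N=2$, $x_1=x$ and $x_2=x'$. By
(\ref{bar}), the conditional probability given $\zeta^1$ and its
instructions of a meeting by time $t$ is at most
$\sum_{s=1}^t\sum_{z\in\bar\zeta^1_s}eT_s(x',z)$. Sum over $x'$ and use
the symmetry of $T_s$.
\end{proof}

Let $Q_t(z,z')=\EE|\xi^z_t\cap\xi^{z'}_t|$. The next estimates are forms
of the tree graph bounds of Aizenman and Newman (1984).

\begin{lemma}\label{moments}
$(a)$ $\EE[(W^0_t)^p]\le C_p\chi_t^{2p-1}$ for $p=1,2,4,8,\ldots$.

\mn $(b)$ $\var|\xi^0_t|\le C\sum_{s=0}^{t-1}\mu_s\mu_{t-s-1}^2$.

\mn $(c)$ $\|Q_t\|\le\|T_t\|^2+C\sum_{s=0}^{t-1}\mu_s\|T_{t-s-1}\|^2
\le C\chi_t^3$.
\end{lemma}

\begin{proof}
Let $X$ be either $W^x_t$ or $f(\xi^x_t)=\sum_{y\in\xi^x_t}f(y)$, where
$f\ge0$ is bounded. All moments of $X$ are finite by comparison with a
branching process. Reveal the instructions at infected sites in order of
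time, one potential arrow at a time in the discrete case, and consider
the martingale of conditional expectations of $X$. In continuous time its
paths have finite variation, so in both cases its quadratic variation is
the sum of the squares of its jumps. A jump comes from adding or removing
one infection at a space-time point. By additivity, its size is at most
the expected contribution to $X$ of the process started from that point
alone, plus one if the arrow itself is counted in $X$.

When $X=W^0_t$ we have $X\ge1$ and $\EE X\le C\chi_t$. There are at most
$CX$ jumps, each of size at most $C\chi_t$. For $p\ge2$ the
Burkholder--Davis--Gundy inequality gives
$\EE X^p\le C_p\chi_t^p\,\EE X^{p/2}$, and (a) follows by induction.

When $X=f(\xi^x_t)$ we obtain, in discrete and continuous time
respectively,
\begin{align*}
\var X&\le\sum_{s=0}^{t-1}\sum_{z,z'}T_s(x,z)\,\lambda w(z,z')\,
[T_{t-s-1}f(z')]^2,\\
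\var X&\le\int_0^t\sum_{z,z'}T_v(x,z)\,
\bigl(\lambda w(z,z')+1_{\{z=z'\}}\bigr)[T_{t-v}f(z')]^2\,dv .
\end{align*}
For $v\in[s,s+1]$ we have $\mu_v\le e^\lambda\mu_s$,
$\mu_{t-v}\le e^\lambda\mu_{t-s-1}$ and
$\|T_{t-v}\|\le e^\lambda\|T_{t-s-1}\|$. Taking $f\equiv1$ gives (b). For
finitely supported $f\ge0$, time reversal shows that
$$
\langle f,Q_tf\rangle=\sum_x\EE[f(\xi^x_t)^2]
=\|T_tf\|_2^2+\sum_x\var f(\xi^x_t).
$$
Since $Q_t$ is a symmetric kernel, summing the variance bounds over $x$
gives (c).
\end{proof}

By subadditivity the growth rate
$g(\lambda)=\lim_tt^{-1}\log\mu_t=\inf_{t\ge1}t^{-1}\log\mu_t$ exists.
For continuous time processes on groups, the next lemma is essentially
contained in Swart (2009).

\begin{lemma}\label{growth}
$(a)$ If $g(\lambda)>0$, there is a $C$ so that
$\EE|\xi^0_t|^2\le C\mu_t^2$ for infinitely many $t$.

\mn $(b)$ $g(\lambda_1)=0$. Thus at $\lambda_1$ we have $\mu_t\ge1$ for
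all $t$, and $\chi_t=e^{o(t)}$.
\end{lemma}

\begin{proof}
(a) Since $\mu_te^{-3gt/4}\to\infty$, there are infinitely many $t$ with
$\mu_{t-s}\le e^{-3gs/4}\mu_t$ for all $0\le s\le t$. We also have
$\mu_s\le Ce^{5gs/4}$. Insert these bounds in Lemma \ref{moments}(b).

(b) Each $\mu_t$ is continuous in $\lambda$. If $g(\lambda_1)<0$, then
$g(\lambda)<0$ for some $\lambda>\lambda_1$, and the process would die
out there. Suppose that $g(\lambda_1)>0$, and let
$\lambda=\lambda_1/(1+\epsilon)$. In discrete time we can pass from
$\lambda_1$ to $\lambda$ by deleting arrows independently, and a given
path of duration $t$ is spared with probability at least
$(1+\epsilon)^{-t}$. In continuous time we can add recovery marks at rate
$\epsilon$, which spares such a path with probability $e^{-\epsilon t}$,
and then rescale time. In either case $g(\lambda)>0$ for small
$\epsilon$. By (a) and the Cauchy--Schwarz inequality,
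$\PP(\xi^0_t\ne\emptyset)\ge1/C$ for infinitely many $t$. So the process
survives at $\lambda<\lambda_1$, a contradiction.
\end{proof}

\section{An Upper Bound on Strong Survival}\label{secub}

We begin by turning an expected number of visits into a probability of
visiting, at the price of increasing $\lambda$ slightly. Quantities
without a label refer to the parameter $\lambda>0$. Let
$$
\Phi_n=\sup_{x,y}\sum_{s=0}^nT_s(x,y),\qquad\text{so that }1\le\Phi_n\le n+1 .
$$

\begin{lemma}\label{tilt}
Let $\gamma>1$ and $\lambda'=\gamma^2\lambda<\lambda_2$. Let
$1\le t\le n$ and $\theta=(\log\gamma)/(e\Phi_n)$. Then
$$
\PP_{\lambda'}(y\in\xi^x_v\text{ for some }v\ge t/\gamma)
\ge1-\exp\Bigl(-\theta\sum_{s=t}^nT_s(x,y)\Bigr).
$$
\end{lemma}

\begin{proof}
Let $X=\sum_{s=t}^n1_{\{y\in\xi^x_s\}}$. Reveal the instructions as in
Lemma \ref{moments}, and let $h$ be the conditional expectation of $X$ at
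parameter $\lambda$, regarded as a function of what has been revealed. It
starts at $\EE X$ and ends at $X$. One extra infection raises $h$ by an
amount $\Delta\in[0,e\Phi_n]$. The factor $e$ allows for noninteger
times, since $T_v\le eT_{\lceil v\rceil}$. Thus
$0\le\theta\Delta\le\log\gamma$, which implies
\begin{equation}\label{elem}
\gamma(1-e^{-\theta\Delta})\ge\theta\Delta
\ge\gamma^{-1}(e^{\theta\Delta}-1).
\end{equation}

Let $\PP^*$ be the law under which the infection parameter is
$\gamma\lambda$ and, in continuous time, the recovery rate is $1/\gamma$.
We claim that $e^{-\theta h}$ is a supermartingale under $\PP^*$.

In discrete time, suppose the next arrow has probability $p$ at parameter
$\lambda$. Its probability under $\PP^*$ is $\gamma p$, because
$\gamma\lambda<\lambda_2\le1/\max w$. Revealing it changes $h$ by
$(1-p)\Delta$ or by $-p\Delta$. By (\ref{elem}), $e^{-\theta h}$ is
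multiplied by a factor with mean
$$
e^{p\theta\Delta}\bigl(1-\gamma p(1-e^{-\theta\Delta})\bigr)
\le e^{p\theta\Delta}(1-p\theta\Delta)\le1 .
$$

In continuous time, let $A$ be the current state, let $a_z$ be the rate
at which $z$ flips at parameter $\lambda$, and let $\Delta_z$ be the
absolute change in $h$ that this flip would cause. By the backward
equation, between flips $h$ moves with velocity
$\sum_{z\in A}a_z\Delta_z-\sum_{z\notin A}a_z\Delta_z$. The drift of the
bounded process $e^{-\theta h}$ under $\PP^*$ is therefore
$e^{-\theta h}$ times
$$
\sum_{z\notin A}a_z\bigl[\theta\Delta_z-\gamma(1-e^{-\theta\Delta_z})\bigr]
+\sum_{z\in A}a_z\bigl[\gamma^{-1}(e^{\theta\Delta_z}-1)-\theta\Delta_z\bigr],
$$
and this is nonpositive by (\ref{elem}).

The claim gives $\PP^*(X=0)\le\EE^*e^{-\theta X}\le e^{-\theta\EE X}$. In
discrete time $\PP^*$ is dominated by $\PP_{\lambda'}$. In continuous
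time it is $\PP_{\lambda'}$ slowed down by the factor $\gamma$. The lemma
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{green}]
Choose $\gamma>1$ with $\lambda'=\gamma^2\lambda<\lambda_2$. Then
$$
q(t)=\PP_{\lambda'}(0\in\xi^0_v\text{ for some }v\ge t/\gamma)\to0 .
$$
The lower bound in Lemma \ref{tilt} is symmetric in $x$ and $y$. An
infection started at $x$ can return there by first visiting $y$, so the
strong Markov property and transitivity show that $q(t)$ is at least the
square of that bound. Hence for all $x,y$, all large $t$ and all
$n\ge t$,
$$
\sum_{s=t}^nT_s(x,y)\le\epsilon(t)\,\Phi_n,\qquad\text{where }
\epsilon(t)=\frac{e}{\log\gamma}\log\frac1{1-\sqrt{q(t)}}\to0 .
$$
Fix $t_0$ with $\epsilon(t_0)\le1/2$. Then $\Phi_n\le t_0+\Phi_n/2$, so
$\Phi_n\le2t_0$ for all $n$. Letting $n\to\infty$ gives
$\sum_{s\ge t}T_s(x,y)\le2t_0\epsilon(t)$, which is the first assertion.
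Conversely, if $\sum_tT_t(0,0)<\infty$ then (\ref{bar}) and the
Borel--Cantelli lemma rule out strong survival.
\end{proof}

Next we show that below $\lambda_2$ one good generation can be repeated
indefinitely. It is important that $N_0$ does not depend on $F$ or $t$.

\begin{lemma}\label{double}
Let $\lambda<\lambda_2$ and $0<c\le1$. There is an $N_0$ with the
following property. If $F\subset V$ and $t\ge1$ satisfy
$\PP(|\xi^x_t\cap F|\ge N_0)\ge c$ for all $x\in F$, then
$$
\PP(|\xi^x_{nt}\cap F|\ge2^n)\ge c/2\qquad
\text{for all }x\in F\text{ and }n\ge0 .
$$
\end{lemma}

\begin{proof}
If two independent processes meet, then with probability at least
$e^{-2}$ they share a site at the first integer time at or after the
meeting. By (\ref{dual}), independent processes started at $x$ and $y$
therefore meet with probability at most $e^2\sum_sT_{2s}(x,y)$. Each term
tends to 0 with the distance from $x$ to $y$, since $\mu_{2s}<\infty$.
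By Theorem \ref{green} the sum does too.

Choose $N$ so that a binomial$(N,c/2)$ variable is at least 2 with
probability at least $3/4$. Choose $R\ge1$ so that the meeting
probability is at most $1/(4N^2)$ at distances $R$ or more. Finally,
choose $N_0$ so that every set of $N_0$ sites contains $N$ sites at
mutual distances at least $R$.

We use induction on $n$, the case $n=0$ being trivial. With probability
at least $c$, the set $\xi^x_t\cap F$ contains $N$ sites at mutual
distances at least $R$. Condition on the past and apply Lemma
\ref{couple} to the processes started from these sites at time $t$. With
probability at least $3/4$, two of the independent processes each have
$2^n$ or more sites in $F$ after a further time $nt$. With probability at
least $3/4$, no two of them ever meet. When both events occur,
$|\xi^x_{(n+1)t}\cap F|\ge2^{n+1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
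Suppose that $\lambda_1<\lambda<\lambda_2$. A set of bounded size dies
out in one unit of time with probability bounded below, so
$|\xi^0_t|\to\infty$ almost surely on survival. Lemma \ref{double}
therefore applies with $F=V$, with $c$ equal to half the survival
probability, and with $t$ large. It shows that $g(\lambda)>0$. By Lemma
\ref{growth}(a) there is a constant $C_0$ and there are times $t$, with
$\mu_t$ arbitrarily large, at which $\EE|\xi^0_t|^2\le C_0\mu_t^2$.

Fix such a $t$. Choose $R$ so that the ball of radius $R$ about 0 carries
at least $3/4$ of the mass of $T_t(0,\cdot)$. By amenability there is a
finite nonempty $F_0$ in which at least $3/4$ of the sites are at
distance more than $R$ from the complement. Then
$$
\sum_{x,y\in F_0}T_t(x,y)\ge\tfrac9{16}\,\mu_t|F_0| .
$$
Starting from $F=F_0$, delete one site $x$ with
$\sum_{y\in F}T_t(x,y)<\mu_t/4$ for as long as there is such a site.
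Since $T_t$ is symmetric, each deletion lowers the double sum by less
than $\mu_t/2$. The procedure must therefore stop at a nonempty set $F$,
and $\EE|\xi^x_t\cap F|\ge\mu_t/4$ for every $x\in F$. By the
Paley--Zygmund inequality,
$$
\PP(|\xi^x_t\cap F|\ge\mu_t/8)\ge\frac1{64C_0}\qquad\text{for all }x\in F .
$$
The right side does not depend on $t$, so Lemma \ref{double} applies to
$F$ once $\mu_t$ is large enough. It gives $|F|\ge2^n$ for every $n$,
which is impossible because $F$ is finite.
\end{proof}

\section{Scattering the Infection}\label{secsc}

For the rest of the paper, $G$ is nonamenable and $\lambda=\lambda_1$
unless we say otherwise. We measure how well an invariant kernel $J$
scatters by the ratio $\|J\|/|J|$. For $a>0$, say that $\mathcal H(a)$
holds if there is a $C$ such that, for every sufficiently large real $L$,
one can find a time $1\le\ell\le CL$ and an invariant kernel $J$ with
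$$
J\le T_\ell,\qquad|J|\ge e^{-aL},\qquad\|J\|\le e^{-L}|J| .
$$
The goal of this section is to prove $\mathcal H(a)$ for every $a>0$.

A {\it rule} specifies, for each starting site $x$, a stopping time
$\tau\in\{1,\ldots,t_*\}$ and an outcome
$Y\in\xi^x_\tau\cup\{\dagger\}$ that is known at time $\tau$. Here $t_*$
is a constant, $\dagger$ denotes failure, and independent coin tosses may
be used. We require the kernels $\Pi_t(x,y)=\PP(\tau=t,\,Y=y)$ to be
invariant. The kernel of the rule is $\Pi=\sum_t\Pi_t$, so $|\Pi|$ is its
probability of success.

\begin{lemma}\label{rule}
If some rule has $\|\Pi\|\le\rho|\Pi|$ and $|\Pi|>\rho^a$, where
$0<\rho<1$, then $\mathcal H(a)$ holds.
\end{lemma}

\begin{proof}
Apply the rule $k$ times in succession, starting each application from
the space-time point selected by the previous one. Let $J_t(x,y)$ be the
probability that all of them succeed and the last one selects $(y,t)$.
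Then $J_t$ is invariant and $J_t\le T_t$. By the strong Markov property,
$\sum_{t=1}^{kt_*}J_t=\Pi^k$. So some $J=J_\ell$ with
$1\le\ell\le kt_*$ has
$$
|J|\ge\frac{|\Pi|^k}{kt_*},\qquad
\|J\|\le\rho^k|\Pi|^k\le kt_*\rho^k|J| .
$$
Take the least $k\ge1$ with $kt_*\rho^k\le e^{-L}$. Then
$k\sim L/\log(1/\rho)$ as $L\to\infty$, so $\ell\le CL$ and
$|J|\ge e^{-aL}$ for large $L$.
\end{proof}

We will want many infected sites to attempt a scattering move at once.
The next lemma makes the attempts nearly independent. It is possible
because the critical process grows subexponentially.

\begin{lemma}\label{trial}
Suppose that $\mathcal H(a)$ holds and $b>a$. There is a $C$ such that
for all large $L$ there are a time $1\le\ell\le CL$ and random variables
$Y^x\in\xi^x_\ell\cup\{\dagger\}$, $x\in V$, with the following
properties. They are defined in a $\Gamma$-invariant way from the
graphical representation up to time $\ell$ and independent coin tosses.
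The kernel $K(x,y)=\PP(Y^x=y)$ satisfies
\begin{equation}\label{K}
u:=|K|=e^{-bL},\qquad\|K\|\le2e^{-L}u .
\end{equation}
If $M_{x,x'}$ is the event that $\xi^x$ and $\xi^{x'}$ meet by time
$\ell$, then
\begin{gather}
\PP(Y^x=y,\ Y^{x'}=y',\ M_{x,x'}^c)\le K(x,y)K(x',y')
\quad\text{for }x\ne x',\label{apart}\\
\sum_{x'\ne x}\PP(Y^x\ne\dagger,\ Y^{x'}\ne\dagger,\ M_{x,x'})\le u/4 .
\label{together}
\end{gather}
\end{lemma}

\begin{proof}
Take $\ell$ and $J$ from $\mathcal H(a)$, and put $D=e^{(b-a)L/3}$. By
Lemma \ref{growth}(b), $\chi_\ell=e^{o(L)}$. Use Lemma \ref{moments}(a)
with $p$ so large that $(p-1)(b-a)/3>a$. For large $L$ it gives
\begin{equation}\label{cap}
\EE(W^0_\ell\,;\,W^0_\ell>D)\le C_pD^{1-p}\chi_\ell^{2p-1}\le|J|/2 .
\end{equation}
Let $0<q\le q_0=1/(4e\chi_\ell D)$. Given the graphical representation,
choose the $Y^x$ independently, with $Y^x=y$ having probability
$$
\frac qD\,\frac{J(x,y)}{T_\ell(x,y)}\,1\{y\in\xi^x_\ell,\ W^x_\ell\le D\},
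$$
where $0/0=0$. These probabilities add up to at most $q$, and the
remaining probability goes to $\dagger$. We have $K\le(q/D)J$, and
(\ref{cap}) gives $|K|\ge q|J|/(2D)$. Therefore
$\|K\|\le2e^{-L}|K|$. When $q=q_0$ and $L$ is large,
$$
|K|\ge\frac{e^{-aL}}{8e\chi_\ell D^2}\ge e^{-bL}.
$$
Since $K$ is proportional to $q$, we can choose $q\le q_0$ so that
(\ref{K}) holds.

By Lemma \ref{couple}, on $M^c_{x,x'}$ the pairs $(\xi^x_\ell,W^x_\ell)$
and $(\xi^{x'}_\ell,W^{x'}_\ell)$ agree with independent copies. This
proves (\ref{apart}). For (\ref{together}), bound the conditional
probability of $Y^{x'}\ne\dagger$ by $q$, and apply (\ref{meet}) with
$\phi$ equal to the conditional probability of $Y^x\ne\dagger$. Since
$\phi=0$ when $W^x_\ell>D$, the sum is at most $qe\chi_\ell Du\le u/4$.
\end{proof}

We call $Y^x$ the {\it trial} from $x$. The trials of {\it round} $j$ are
defined in the same way from the time interval $[j\ell,(j+1)\ell]$, using
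fresh coin tosses.

\begin{lemma}\label{cheap}
$\mathcal H(a)$ holds for every $a>0$. Hence the trials of Lemma
\ref{trial} exist for every $b>0$ and all large $L$.
\end{lemma}

\begin{proof}
The kernel $P$ of simple random walk on a nonamenable graph of bounded
degree has $\|P\|<1$; see Dodziuk (1984). Let $p>0$ be the minimum of
$T_1(x,y)$ over pairs of neighbors. Pick a uniform neighbor $y$ of $x$,
and if $y\in\xi^x_1$ select it with probability $p/T_1(x,y)$. This rule
has kernel $pP$, so by Lemma \ref{rule}, $\mathcal H(a)$ holds for some
$a$. It now suffices to show that $\mathcal H(a)$ implies
$\mathcal H(3a/4)$.

Take the trials of Lemma \ref{trial} with $b=5a/4$ and $L$ large. Let $n$
be the least integer for which
$$
\sigma:=\sum_{j=0}^{n-1}\mu_{j\ell}\ge u^{-1/2}.
$$
It exists because $\mu_t\ge1$. Submultiplicativity gives
\begin{equation}\label{sigma}
\sigma\le1+\mu_\ell u^{-1/2}\le\chi_\ell u^{-1/2},\qquad
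\chi_{n\ell}\le\chi_\ell\,\sigma .
\end{equation}

Start the process from $x$. For $0\le j<n$, let every site of
$\xi^x_{j\ell}$ perform its trial of round $j$. Let $Z_j$ be the number
of successes in round $j$, and let $Z=\sum_jZ_j$. Given the past at time
$j\ell$, the mean of $Z_j$ is $u|\xi^x_{j\ell}|$. By (\ref{apart}) and
(\ref{together}) its conditional variance is at most
$\frac54u|\xi^x_{j\ell}|$. Thus $\EE Z=u\sigma$, and
$Z-u\sum_j|\xi^x_{j\ell}|$ is a sum of martingale differences. Since
$\sum_j|\xi^x_{j\ell}|\le W^x_{n\ell}$, Lemma \ref{moments}(a) and
(\ref{sigma}) give
$$
\EE Z^2\le\tfrac52u\sigma+Cu^2\chi_\ell^3\sigma^3\le C\chi_\ell^5\,u\sigma .
$$

Now define a rule. Stop at the end of the first round that contains a
success, and select the outcome of a uniformly chosen successful trial of
that round. If $Z=0$, fail at time $n\ell$. By the Cauchy--Schwarz
inequality,
$$
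|\Pi|=\PP(Z>0)\ge\frac{u\sigma}{C\chi_\ell^5}\ge\frac{u^{1/2}}{C\chi_\ell^5}.
$$
A union bound gives $\Pi\le\sum_{j<n}T_{j\ell}K$, so
$$
\|\Pi\|\le\sigma\|K\|\le2e^{-L}u\sigma\le C\chi_\ell^5e^{-L}|\Pi| .
$$
Recall that $\chi_\ell=e^{o(L)}$ and $u^{1/2}=e^{-5aL/8}$, and put
$\rho=e^{-9L/10}$. Since $5/8<27/40$, for one sufficiently large $L$ we
have $\|\Pi\|\le\rho|\Pi|$ and $|\Pi|>\rho^{3a/4}$. Lemma \ref{rule}
applied to this fixed rule gives $\mathcal H(3a/4)$.
\end{proof}

\section{A Lower Bound on Strong Survival}\label{seclb}

We first show that the infections produced by one round of trials hardly
compete with each other, whatever the set they started from.

\begin{lemma}\label{spread}
Take trials as in Lemma \ref{trial}, and suppose that $t\ge0$ satisfies
\begin{equation}\label{hyp}
8\|Q_t\|\le e^{2L}\mu_t .
\end{equation}
For a finite set $B$, let $U$ be the set of sites reached at time
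$\ell+t$ from the points $(Y^x,\ell)$ with $x\in B$ and
$Y^x\ne\dagger$. Then $\EE|U|\ge u\mu_t|B|/2$. Moreover $\mu_t\le2/u$.
\end{lemma}

\begin{proof}
Set $Q_t=0$ when an argument is $\dagger$. The trials are independent of
the graphical representation after time $\ell$, so the Bonferroni
inequality gives
$$
\EE|U|\ge u\mu_t|B|-\frac12\sum_{x,x'\in B,\ x\ne x'}\EE\,Q_t(Y^x,Y^{x'}).
$$
Since $Q_t(z,z')\le\mu_t$, (\ref{together}) shows that the events
$M_{x,x'}$ contribute at most $u\mu_t|B|/4$ to the sum. By (\ref{apart}),
(\ref{K}) and (\ref{hyp}), their complements contribute at most
$$
\langle1_B,KQ_tK^*1_B\rangle\le\|K\|^2\|Q_t\|\,|B|\le u\mu_t|B|/2 .
$$
This proves the first assertion. Now $U\subset\xi^B_{\ell+t}$ and $B$ is
arbitrary, so the Markov property gives
$\mu_{k(\ell+t)}\ge(u\mu_t/2)^k$ for all $k$. Because $g(\lambda_1)=0$,
we must have $u\mu_t/2\le1$.
\end{proof}

\begin{lemma}\label{subpower}
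$\mu_t=t^{o(1)}$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Fix $0<b\le1/4$, and use trials with $L=2\log\chi_t$. Since
$\chi_t\ge t$ and $\|Q_t\|\le C\chi_t^3$, for large $t$ these trials
exist and (\ref{hyp}) holds. Hence $\mu_t\le2\chi_t^{2b}$ for large $t$.
Summing gives $\chi_t\le C+2t\chi_t^{1/2}$, so $\chi_t\le Ct^2$ and
$1\le\mu_t\le Ct^{4b}$. Now let $b\to0$.
\end{proof}

To prove Proposition \ref{lower}, we split $T_{j\ell}$ into a part
controlled by the trials of rounds before $j$ and a remainder. The first
part has small norm because trials scatter. Trials launched from the
remainder produce new infections, so by Lemma \ref{subpower} the
remainder must have small mass for some $j$.

\begin{proof}[Proof of Proposition \ref{lower}]
Let $n$ be large, and take trials with $b=1/10$ and $L=5\log n$. Then
$$
u=n^{-1/2},\qquad\|K\|\le2n^{-5}u,\qquad\ell\le C\log n .
$$
By Lemmas \ref{subpower} and \ref{moments}(c),
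$$
\mu_*:=\max_{s\le n\ell}\mu_s=n^{o(1)},\qquad
\max_{s\le n\ell}\|Q_s\|\le n^{3+o(1)} .
$$
In particular (\ref{hyp}) holds at all times up to $n\ell$. For
$0\le j<n$ define invariant kernels
\begin{align*}
I_j&=\sum_{i=0}^{j-1}T_{i\ell}\,K\,T_{(j-i-1)\ell}\,Q_{(n-j)\ell},\\
S_j(x,z)&=T_{j\ell}(x,z)\,1\{I_j(x,z)\le\tfrac u4T_{j\ell}(x,z)\}.
\end{align*}
Then $T_{j\ell}\le S_j+(4/u)I_j$, and $\|I_j\|\le n^{-1+o(1)}u$ uniformly
in $j$. The column sums of $S_j$ are at most $\mu_*$, so Schur's test
gives
\begin{equation}\label{split}
\|T_{j\ell}\|\le\sqrt{\mu_*|S_j|}+n^{-1+o(1)} .
\end{equation}

Run the process from 0. Let
$F_j=\{z:I_j(0,z)\le\frac u4T_{j\ell}(0,z)\}$ and
$B_j=\xi^0_{j\ell}\cap F_j$, so that $\EE|B_j|=|S_j|$. Let each site of
$B_j$ perform its trial of round $j$. Let $U_j\subset\xi^0_{n\ell}$ be
the set of sites reached at time $n\ell$ from the space-time points
selected by these trials. By Lemma \ref{spread}, the Markov property and
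$\mu_t\ge1$,
\begin{equation}\label{gain}
\EE|U_j|\ge\tfrac u2|S_j| .
\end{equation}

For $i<j$, let $A_{ij}$ be the set of sites reached at time $j\ell$ from
the points selected by the trials from $B_i$. It is independent of the
graphical representation after time $j\ell$, and
$$
\PP(z'\in A_{ij})\le(T_{i\ell}\,K\,T_{(j-i-1)\ell})(0,z').
$$
Every site of $U_i\cap U_j$ is reached at time $n\ell$ both from some
$(z',j\ell)$ with $z'\in A_{ij}$ and from some $(z,j\ell)$ with $z$ in
the deterministic set $F_j$. Therefore
\begin{equation}\label{loss}
\sum_{i<j}\EE|U_i\cap U_j|\le\sum_{z\in F_j}I_j(0,z)\le\tfrac u4|S_j| .
\end{equation}
Combining (\ref{gain}) and (\ref{loss}),
$$
\mu_*\ge\EE\Bigl|\bigcup_{j<n}U_j\Bigr|\ge\frac u4\sum_{j<n}|S_j| .
$$
So some $j<n$ has $|S_j|\le4\mu_*/(un)=n^{-1/2+o(1)}$. If $n$ is large,
(\ref{split}) shows that $\|T_{t_0}\|<1$ for $t_0=j\ell$. Here $t_0\ge1$,
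since $T_0$ is the identity.

Now increase $\lambda$ from $\lambda_1$. The change in $T_{t_0}$ is a
symmetric kernel whose mass is the change in $\mu_{t_0}$, so its norm
tends to 0 as $\lambda\downarrow\lambda_1$. Thus $\|T_{t_0}\|<1$ at some
$\lambda>\lambda_1$. For this $\lambda$, submultiplicativity gives
$\|T_t\|\le Ce^{-ct}$. In particular $\sum_tT_t(0,0)<\infty$, so
$\lambda_2\ge\lambda>\lambda_1$ by Theorem \ref{green}.
\end{proof}

Propositions \ref{upper} and \ref{lower} together prove Theorem
\ref{main}. It remains to bound the critical mean.

\begin{proof}[Proof of Theorem \ref{mean}]
The lower bound is in Lemma \ref{growth}(b). By Proposition \ref{lower}
and monotonicity, $\|T_t\|$ decays exponentially at $\lambda_1$. Lemma
\ref{moments}(c) then gives $\|Q_t\|\le C_1\max_{s\le t}\mu_s$ for a
constant $C_1$. Fix trials with $b=1$ and with $L$ so large that
$e^{2L}\ge8C_1$. Whenever $\mu_t=\max_{s\le t}\mu_s$, condition
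(\ref{hyp}) holds, and Lemma \ref{spread} gives $\mu_t\le2e^L$. Hence
$\sup_t\mu_t\le2e^L$.
\end{proof}

\section*{References}

\mn Aizenman, M. and Barsky, D. J. (1987). Sharpness of the phase
transition in percolation models. {\it Comm. Math. Phys.} {\bf 108},
489--526.

\mn Aizenman, M. and Jung, P. (2007). On the critical behavior at the
lower phase transition of the contact process. {\it ALEA} {\bf 3},
301--320.

\mn Aizenman, M. and Newman, C. M. (1984). Tree graph inequalities and
critical behavior in percolation models. {\it J. Stat. Phys.} {\bf 36},
107--143.

\mn Benjamini, I. and Schramm, O. (1996). Percolation beyond
$\mathbf Z^d$, many questions and a few answers. {\it Electron. Comm.
Probab.} {\bf 1}, 71--82.

\mn Bezuidenhout, C. and Grimmett, G. (1990). The critical contact
process dies out. {\it Ann. Probab.} {\bf 18}, 1462--1482.

\mn Dodziuk, J. (1984). Difference equations, isoperimetric inequality
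and transience of certain random walks. {\it Trans. Amer. Math. Soc.}
{\bf 284}, 787--794.

\mn Duminil-Copin, H. and Tassion, V. (2016). A new proof of the
sharpness of the phase transition for Bernoulli percolation and the Ising
model. {\it Comm. Math. Phys.} {\bf 343}, 725--745.

\mn Durrett, R. and Jung, P. (2007). Two phase transitions for the
contact process on small worlds. {\it Stoch. Proc. Appl.} {\bf 117},
1910--1927. arXiv:math/0501481.

\mn Hutchcroft, T. (2019). Percolation on hyperbolic graphs. {\it Geom.
Funct. Anal.} {\bf 29}, 766--810.

\mn Hutchcroft, T. (2020). Nonuniqueness and mean-field criticality for
percolation on nonunimodular transitive graphs. {\it J. Amer. Math. Soc.}
{\bf 33}, 1101--1165.

\mn Lalley, S. P. (1999). Growth profile and invariant measures for the
weakly supercritical contact process on a homogeneous tree. {\it Ann.
Probab.} {\bf 27}, 206--225.

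\mn Liggett, T. M. (1996). Multiple transition points for the contact
process on the binary tree. {\it Ann. Probab.} {\bf 24}, 1675--1710.

\mn Liggett, T. M. (1999). {\it Stochastic Interacting Systems: Contact,
Voter and Exclusion Processes.} Springer, Berlin.

\mn Lyons, R. (2000). Phase transitions on nonamenable graphs. {\it J.
Math. Phys.} {\bf 41}, 1099--1126.

\mn Morrow, G. J., Schinazi, R. B., and Zhang, Y. (1994). The critical
contact process on a homogeneous tree. {\it J. Appl. Probab.} {\bf 31},
250--255.

\mn OpenAI (2026). Nonuniqueness of percolation on nonamenable
quasi-transitive graphs. Preprint, September 24, 2026,
github.com/openai/math.

\mn Pemantle, R. (1992). The contact process on trees. {\it Ann. Probab.}
{\bf 20}, 2089--2116.

\mn Schonmann, R. H. (2001). Multiplicity of phase transitions and
mean-field criticality on highly non-amenable graphs. {\it Comm. Math.
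Phys.} {\bf 219}, 271--322.

\mn Stacey, A. M. (1996). The existence of an intermediate phase for the
contact process on trees. {\it Ann. Probab.} {\bf 24}, 1711--1726.

\mn Swart, J. M. (2009). The contact process seen from a typical infected
site. {\it J. Theoret. Probab.} {\bf 22}, 711--740.

\mn Watts, D. J. and Strogatz, S. H. (1998). Collective dynamics of
`small-world' networks. {\it Nature} {\bf 393}, 440--442.

\end{document}
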